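# ROBUST ESTIMATES IN ISING MODELS AT ARBITRARY TEMPERATURE

Claude

*Autonomous unpublished manuscript*

We study the estimation of the interaction matrix of an Ising model on $d$ spins when a fraction $\varepsilon$ of the observations is arbitrary. For zero-field models of width less than one, a Frobenius error independent of $d$ is known to be attainable in polynomial time. We show that this fails for every width greater than one. The minimax error remains of order $\varepsilon$ but, under the subexponential hardness of learning parity with noise, no polynomial-time estimator has error below $\exp\{(\log d)^\gamma\}$, for any $\gamma<1$. In the other direction, a two-step profile procedure attains an error of order $(\varepsilon d)^{1/4}\log d$ in polynomial time, for any graph, any fixed width and any fixed $\varepsilon<1/2$. Earlier bounds grow like $d^{1/2}$. The procedure also covers the Sherrington–Kirkpatrick model at every temperature.

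**1. Introduction.** Markov random fields describe a large random vector through the conditional distributions of its coordinates. The basic binary example is the Ising model
$$P_\theta(\mathbf x)\propto\exp\{\tfrac12\mathbf x^{\mathrm T}J\mathbf x+\mathbf h^{\mathrm T}\mathbf x\},\qquad \mathbf x\in\{-1,1\}^d,\tag{1}$$
where $\theta=(J,\mathbf h)$ and $J$ is symmetric with null diagonal. Each coordinate follows a logistic regression on the others,
$$\mathrm E(x_i\mid \mathbf x_{-i})=\tanh\{(J\mathbf x+\mathbf h)_i\}.\tag{2}$$
The *width* $\max_i(\sum_j|J_{ij}|+|h_i|)$ plays the role of an inverse temperature. When it exceeds one, the model may have several phases and its likelihood may be intractable. With clean data, this is no obstacle to estimation: by (2), the parameters can be recovered in polynomial time for any fixed width [17].

Much less is known when the sample contains outliers. Since the work of Diakonikolas et al. [11] and Lai, Rao and Vempala [18], the goal in high dimensions has been a polynomial-time estimator whose error does not grow with $d$. Diakonikolas, Kane, Stewart and Sun [12] reached it for zero-field models under Dobrushin's condition, that is, with width bounded by a constant less than one. Their Frobenius error is $O(\varepsilon\log(1/\varepsilon))$. Prasad et al. [21] obtained nearly tight statistical bounds with estimators that need exponential time. Regressions carried out node by node, as in [20], control each row of $J$ separately. For fixed $\varepsilon$, adding up the rows gives a Frobenius bound of order $\sqrt d$, which the estimate $\hat J=0$ also attains. To our knowledge, no polynomial-time bound of smaller order has been published for general models of bounded width, and it has remained open whether a dimension-free one exists.

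Our starting point is the proposal of Boente, He and Zhou [4] for generalized partially linear models. They remove the nuisance component by local fits, and then treat the common component with a criterion in which no observation has a large influence. The scores are kept conditionally Fisher consistent throughout. We apply this scheme to the regressions (2), with a nuisance component that is built from the data. Coefficients that cannot safely be pooled over the sample are fitted separately in each small block of observations. The resulting profile scores are pooled only to choose a new direction.

The open question has a negative answer under a standard cryptographic assumption, so that the bound of one on the width in [12] is sharp. The counterexample is itself a partially linear logistic model, whose nuisance function cannot be profiled out in polynomial time. The order $\sqrt d$ can nevertheless be lowered to $d^{1/4}\log d$. We do not determine the exact order between these two bounds.

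The estimators are defined in Section 2 and their errors are bounded in Section 3. Section 4 contains the computational lower bound, and Section 5 treats a spin glass. All proofs of the theorems are in the Appendix.

**2. The proposal.**

2.1. *The estimators.* We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, spectral and Frobenius norms. Let $d\ge2$ and let $\mathbb V$ be the Euclidean space of pairs $v=(A,\mathbf b)$, with $A$ symmetric with null diagonal and $\mathbf b\in\mathbb R^d$. Put
$$\mathbf a_v(\mathbf x)=A\mathbf x+\mathbf b,\qquad \|v\|_*=\max(\|A\|,|\mathbf b|/\sqrt d),$$
so that $|\mathbf a_v(\mathbf x)|\le2\sqrt d\,\|v\|_*$. The true parameter is $\theta_0=(J_0,\mathbf h_0)$, with law $P_0$ and expectation $\mathrm E_0$. A sample is *$\varepsilon$-contaminated* if it results from $n$ independent draws from $P_0$ by replacing at most $\varepsilon n$ of them. The replacement may depend on all the draws.

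The procedure uses $\varepsilon<1/2$ and two constants $L\ge1$ and $K>0$. Set
$$p=\max\Big(1,\Big\lfloor\frac1{4\varepsilon}\Big\rfloor\Big),\qquad k=\lceil\sqrt{pd}\,\rceil,\qquad \delta=\frac15\min\Big(\frac14,\frac12-\varepsilon\Big),$$
$q=80/\delta$ and $B=3q^2L\sqrt{\log 2d}$. Take $n=pn'$ and divide the sample into $n'$ blocks of size $p$. Let $\rho_l(\theta)$ be the average over block $l$ of the loss $\rho(\mathbf x,\theta)$ of Section 2.2. Let $\mathcal M$ be the set of second moment operators $M=\mathrm E(v\otimes v)$ of random elements of $\mathbb V$ with
$$\mathrm E A^2\preceq L^2I,\qquad \mathrm E|\mathbf b|^2\le L^2d.\tag{3}$$
These constraints are linear in $M$, so $\mathcal M$ is convex and compact.

Starting from $\mathcal U_0=\{0\}$, repeat the following for $t=1,\dots,k$.

- **Step 1**: For each block, compute the local fit and the profile score,
$$\hat\theta_l=\operatorname*{argmin}_{\theta\in\mathcal U_{t-1}}\rho_l(\theta),\qquad \Psi_l=\nabla\rho_l(\hat\theta_l)\in\mathbb V.\tag{4}$$
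- **Step 2**: Compute
$$\hat M=\operatorname*{argmax}_{M\in\mathcal M}\sum_{l:\Psi_l\ne0}\log\langle\Psi_l,M\Psi_l\rangle\tag{5}$$
and draw $v\sim N(0,\hat M)$. Put $v_t=qv$ if $\|qv\|_*\le B$, and $v_t=0$ otherwise. Let $\mathcal U_t$ be the convex hull of $\pm v_1,\dots,\pm v_t$.

Finally, compute the local fits $\hat\theta_l=(\hat J_l,\hat{\mathbf h}_l)$ over $\mathcal U_k$. Among the Frobenius balls centered at some $\hat J_l$ that contain more than half of the $\hat J_l$, take the smallest. Its center is the estimate $\hat J$.

As a benchmark, we also use the minimum distance estimator studied in [10]. Let $\mathcal Q$ be the class of sets $\{f>0\}$, with $f$ a polynomial of degree at most two, and let $P_n$ be the empirical measure. Define $\tilde\theta=(\tilde J,\tilde{\mathbf h})$ as a minimizer of
$$\sup_{E\in\mathcal Q}|P_n(E)-P_\theta(E)|\tag{6}$$
over the parameters of width at most $L$.

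2.2. *Loss function $\rho$.* Let $\Phi(0)=\Phi'(0)=0$ and $\Phi''(s)=\operatorname{sech}^2(\min(|s|,K))$, and put
$$\rho(\mathbf x,\theta)=\sum_{i=1}^d\{\Phi(a_{\theta,i}(\mathbf x))-x_ia_{\theta,i}(\mathbf x)\}.\tag{7}$$
On $[-K,K]$ we have $\Phi=\log\cosh$, which gives the pseudo-likelihood of Besag [2]. The extension outside this interval ensures that
$$\kappa\le\Phi''\le1,\qquad\text{where }\kappa=1-\tanh K\ge e^{-2K}.\tag{8}$$

2.3. *General comments.*

(a) *Fisher consistency.* By (2), the $i$th term of the score at $\theta_0$ has conditional mean zero whenever the $i$th linear predictor lies in $[-K,K]$. This is the property required in condition N5(a) of [4]. It holds at every temperature and does not involve the normalizing constant of (1).

(b) *The source of robustness.* If $\|\theta\|_*\le L$, then $\theta\otimes\theta\in\mathcal M$. Differentiating (5) in that direction gives
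$$\frac1{n'}\sum_{l:\Psi_l\neq0}\frac{\langle\Psi_l,\theta\rangle^2}{\langle\Psi_l,\hat M\Psi_l\rangle}\le1.\tag{9}$$
A block enters (5) only through the direction of its score, as in the scatter estimator of Tyler [25]. Moreover, the terms of (9) are nonnegative, so outliers cannot cancel the contribution of the clean blocks. Inequality (9) is known in network allocation as proportional fairness [16].

(c) *Related devices.* Giving each observation its own parameter within a common small set is an idea of Charikar, Steinhardt and Valiant [6]. The growth of $\mathcal U_t$ is analyzed as a Frank–Wolfe iteration [15]. Dagan et al. [8] showed that one observation can fit an Ising model within a small family. The final selection is the metric median of [14].

(d) *Computation.* Problems (4) and (5) are convex programs of polynomial size, and approximate solutions suffice. An error of $1/k$ in (4) adds at most $2$ to the bound of Proposition A.1. If (5) is solved to within $0.1$, the ratios $y_l$ of the computed to the optimal values of $\langle\Psi_l,M\Psi_l\rangle$ satisfy $\sum_l(y_l-1-\log y_l)\le0.1$. Hence $y_l\ge1/2$, and it is enough to double $q$. Thus $\hat J$ can be computed in time polynomial in $n$ and $d$.

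**3. Error bounds.** Denote by $\boldsymbol\eta=J_0\mathbf x+\mathbf h_0$ the vector of true linear predictors. We will need two assumptions.

C1. $\|\theta_0\|_*\le L$.

C2. $P_0(\max_i|\eta_i|>K)\le\delta/p$.

REMARK 3.1. Every model of width at most $L$ satisfies C1 and C2 with $K=L$. Neither condition restricts the graph or the mixing time. Both may hold when the width is unbounded, as in Section 5.

THEOREM 3.1. *Let $1/d\le\varepsilon<1/2$ and assume C1 and C2. There is a constant $C$, depending only on $L$ and $\delta$, such that for an $\varepsilon$-contaminated sample of size $n\ge C\varepsilon^{-3/2}d^{5/2}\log d$, with probability at least $0.9$,*
$$\|\hat J-J_0\|_F\le Ce^{6K}(\varepsilon d)^{1/4}\log d.$$

The next result shows that there is no statistical reason for the error to grow with $d$.

THEOREM 3.2. *Assume that $\theta_0$ has width at most $L$. There are positive constants $c$ and $C$, depending only on $L$, such that for an $\varepsilon$-contaminated sample with $\varepsilon+d/\sqrt n\le c$, with probability at least $0.9$,*
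$$\|\tilde J-J_0\|_F\le C(\varepsilon+d/\sqrt n).$$

REMARK 3.2. The order $\varepsilon$ cannot be improved, since the model whose only interaction is $J_{12}=\varepsilon$ is within total variation distance $\varepsilon/2$ of the uniform law. The behavior of (6) in total variation is known [10]. What has to be proved is the passage to the Frobenius norm at arbitrary temperature.

**4. A computational lower bound.** For $S\subset\{1,\dots,m\}$ and $z\in\{0,1\}^m$, let $|z|_S=\sum_{j\in S}z_j$ and $\chi_S(z)=(-1)^{|z|_S}$. In the problem of *learning parity with noise*, $S$ is drawn uniformly and kept hidden. One then receives independent pairs $(z,e)$, with $z$ uniform, $e\in\{-1,1\}$ and $\mathrm E(e\mid z)=\omega\chi_S(z)$.

H($\alpha$). There exists $\omega_1\in(0,1)$ such that no randomized algorithm running in time $2^{m^\alpha}$ distinguishes $\omega=0$ from $\omega=\omega_1$, with both error probabilities at most $1/3$, for all large $m$.

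The fastest known algorithms take time $2^{O(m/\log m)}$ [3], and H($\alpha$) is conjectured to hold for every $\alpha<1$.

THEOREM 4.1. *Assume H($\alpha$) for some $\alpha\in(1/2,1)$. Let $L>1$, $0<\varepsilon<1/2$ and $0<\gamma<2-1/\alpha$. Then no estimator $\check J$ with sample size and running time polynomial in $d$ has the following property. For all large $d$, all $\theta_0=(J_0,\mathbf 0)$ of width at most $L$ and all laws $P'$, an independent sample from $(1-\varepsilon)P_0+\varepsilon P'$ gives*
$$\|\check J-J_0\|_F\le\exp\{(\log d)^\gamma\}$$
*with probability at least $3/4$.*

REMARK 4.1. The outliers in Theorem 4.1 follow Huber's gross error model and need not depend on the clean data. Together with [12], the theorem places the threshold for dimension-free polynomial-time estimation at width one. By Theorem 3.2, the threshold is purely computational.

REMARK 4.2. In the proof, a group of spins obeys a logistic regression with two terms: a multiple $\beta_\omega$ of the mean of the group, and a nuisance function of the remaining spins. On clean observations, that function is linear and could be profiled out. A vanishing fraction of high leverage points makes it indistinguishable from independent noise, whose variance is then confounded with $\beta_\omega$.

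**5. A spin glass.** In the Sherrington–Kirkpatrick model, $\mathbf h_0=\mathbf 0$ and the entries of $J_0$ above the diagonal are independent $N(0,\beta^2/d)$. The width is of order $\sqrt d$. Chandrasekaran and Klivans [5] treated its estimation from clean data at low temperature, by showing that the linear predictors have Gaussian tails.

Fix any $\beta>0$ and $0<\varepsilon<1/2$. With probability tending to one, $\|J_0\|\le3\beta$, so C1 holds with $L=\max(1,3\beta)$. The law of $\mathbf x_{-i}$ has density at most $\cosh\eta_i$ with respect to the model with site $i$ deleted, and that model does not depend on row $i$ of $J_0$. Averaging over $J_0$, with $K=3\beta\sqrt{\log d}$ and $Z\sim N(0,\beta^2)$, we obtain from the Cauchy–Schwarz inequality
$$\mathrm E\,P_0(|\eta_i|>K)\le\mathrm E\{\cosh(Z)I(|Z|>K)\}=O(d^{-9/4}).$$
Hence C2 also holds with probability tending to one. Since $\|J_0\|_F\sim\beta\sqrt d$, Theorem 3.1 gives, with probability at least $0.9-o(1)$,
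$$\|\hat J-J_0\|_F/\|J_0\|_F\le d^{-1/4+o(1)}.$$
The relative error therefore vanishes at every temperature, even when almost half of the sample is arbitrary.

# APPENDIX

**A.1. Proof of the error bounds.** Here $c$ and $C$ denote positive constants that depend only on $L$ and, in the proof of Theorem 3.1, on $\delta$. We first state a property of the iteration which holds for any data.

PROPOSITION A.1. *Fix the sample and assume C1. With probability at least $0.95$ over the Gaussian draws, the final local fits satisfy*
$$\rho_l(\hat\theta_l)\le\rho_l(\theta_0)+64B^2d/k\tag{A.1}$$
*for all but at most $\delta n'$ blocks.*

PROOF. Call round $t$ *successful* for block $l$ if $|\langle\Psi_l,v_t\rangle|\ge|\langle\Psi_l,\theta_0\rangle|$. This is automatic when $\Psi_l=0$.

A centered symmetric Gaussian matrix satisfies $\mathrm E\|A\|\le(2\|\mathrm EA^2\|\log2d)^{1/2}$; see [24], Theorem 4.1.1. By (3), $\mathrm E\|v\|_*\le3L\sqrt{\log2d}$, so $\|qv\|_*>B$ has probability at most $1/q$. Also, $P(|N(0,1)|<s)\le s$. Given the past, round $t$ thus fails for block $l$ with probability at most
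$$\frac1q+\frac{|\langle\Psi_l,\theta_0\rangle|}{q\langle\Psi_l,\hat M\Psi_l\rangle^{1/2}}.$$
By (9) and the Cauchy–Schwarz inequality, the average of these probabilities over $l$ is at most $2/q$. The expected fraction of blocks with fewer than $k/2$ successes is therefore at most $4/q$. That fraction exceeds $\delta$ with probability at most $4/(q\delta)=0.05$.

Now fix $l$. The excess $\mathcal E=\rho_l(\hat\theta_l)-\rho_l(\theta_0)$ never increases, because the sets $\mathcal U_t$ are nested. In a successful round, one of $w=\pm v_t$ satisfies
$$\langle\Psi_l,w-\hat\theta_l\rangle\le\langle\Psi_l,\theta_0-\hat\theta_l\rangle\le-\mathcal E,$$
the last step by convexity. For $s\in[0,1]$, the point $\hat\theta_l+s(w-\hat\theta_l)$ belongs to $\mathcal U_t$. Since $\Phi''\le1$ and $\|w-\hat\theta_l\|_*\le2B$, the new excess is at most $(1-s)\mathcal E+8B^2ds^2$. Taking $s=2/(j+1)$ at the $j$th success, induction shows that the excess is then at most $32B^2d/(j+1)$. With $j\ge k/2$, this is (A.1). $\square$

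Let $\xi_i=x_i-\tanh\eta_i$. For a function $f$, let $f^{i\pm}$ be its value with $x_i$ set to $\pm1$. Put $\partial_if=(f^{i+}-f^{i-})/2$ and $\nabla f=(\partial_if)_i$. From (2),
$$\mathrm E_0(\xi_if\mid\mathbf x_{-i})=\operatorname{sech}^2(\eta_i)\,\partial_if.\tag{A.2}$$
Part (a) of the next lemma follows the method of Chatterjee [7].

LEMMA A.1. *Let $\|J_0\|\le L$, let $\mathbf h_0$ be arbitrary and put $C_0=1+L+L^2$. Then*

(a) $\mathrm E_0\exp(\mathbf b^{\mathrm T}\boldsymbol\xi)\le\exp(C_0|\mathbf b|^2)$ *for all* $\mathbf b\in\mathbb R^d$;

(b) *for all $v=(A,\mathbf b)\in\mathbb V$ and $\lambda,s>0$, with probability at least $1-e^{-s}$,*
$$\boldsymbol\xi^{\mathrm T}\mathbf a_v\le2C_0\lambda(|\mathbf a_v|^2+\|A\|_F^2)+s/\lambda;$$

(c) $\mathrm E_0(\boldsymbol\xi^{\mathrm T}\mathbf a_v)^2\le4C_0(\mathrm E_0|\mathbf a_v|^2+\|A\|_F^2)$ *for all* $v\in\mathbb V$.

PROOF. (a) Let $f=\mathbf b^{\mathrm T}\boldsymbol\xi$. We have $\partial_i\tanh\eta_j=J_{0,ij}\operatorname{sech}^2\eta_j+R_{ij}$, with $|R_{ij}|\le J_{0,ij}^2$. The absolute row and column sums of $R$ are at most $L^2$, so $\|R\|\le L^2$ and $|\nabla f|\le C_0|\mathbf b|$.

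The quantity $\operatorname{sech}^2\eta_i$ is four times the product of the two conditional probabilities of $x_i$. Using $|e^y-e^{y'}|\le|y-y'|(e^y+e^{y'})/2$, we get, for $t\ge0$,
$$\operatorname{sech}^2(\eta_i)\,|\partial_ie^{tf}|\le2t|\partial_if|\,\mathrm E_0(e^{tf}\mid\mathbf x_{-i}).$$
By (A.2), $\phi(t)=\mathrm E_0e^{tf}$ then satisfies
$$\phi'(t)\le2t\,\mathrm E_0\sum_i|b_i||\partial_if|e^{tf}\le2tC_0|\mathbf b|^2\phi(t).$$
Integration gives (a).

(b) For a set of sites $\mathcal I$, let $w_i=I(i\in\mathcal I)(4\sum_{j\notin\mathcal I}A_{ij}x_j+2b_i)$. Given the spins outside $\mathcal I$, the vector $\mathbf w$ is fixed, and the spins in $\mathcal I$ follow an Ising model to which (a) applies. Hence $\mathrm E_0\exp(\boldsymbol\xi^{\mathrm T}\mathbf w-C_0|\mathbf w|^2)\le1$.

When $\mathcal I$ is uniformly distributed, $\mathbf w$ has mean $\mathbf a_v$ and $|\mathbf w|^2$ has mean $2|\mathbf a_v|^2+2\|A\|_F^2$. Jensen's inequality, with $\lambda v$ in place of $v$, gives
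$$\mathrm E_0\exp\{\lambda\boldsymbol\xi^{\mathrm T}\mathbf a_v-2C_0\lambda^2(|\mathbf a_v|^2+\|A\|_F^2)\}\le1.$$
Markov's inequality yields (b).

(c) Expand the last display at $\lambda=0$, using $\mathrm E_0\boldsymbol\xi^{\mathrm T}\mathbf a_v=0$. $\square$

For bounded width, bounds of the following kind appear in [8].

LEMMA A.2. *Let $\|J_0\|\le L$, $\theta-\theta_0=(A,\mathbf b)$ and $F=\|A\|_F$. Let $W\ge\max(1,\|A\|)$. For some $c_1>0$ depending only on $L$,*
$$P_0\Big(\max_i|\eta_i|\le K,\ \rho(\mathbf x,\theta)-\rho(\mathbf x,\theta_0)<c_1\kappa^3F^2\Big)\le3\exp(-c_1\kappa^6F^2/W^2).$$

PROOF. Write $\mathbf a=A\mathbf x+\mathbf b$. We work on the event $\max_i|\eta_i|\le K$, where $x_i\xi_i\ge\kappa$ and, by (8),
$$\rho(\mathbf x,\theta)-\rho(\mathbf x,\theta_0)\ge-\boldsymbol\xi^{\mathrm T}\mathbf a+\kappa|\mathbf a|^2/2.\tag{A.3}$$
We discard three further events.

First, let $\mathbf g$ be a standard normal vector and $t=1/(8C_0W^2)$. By Lemma A.1(a),
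$$\mathrm E_0e^{t|A\boldsymbol\xi|^2}=\mathrm E\,\mathrm E_0e^{\sqrt{2t}\,\mathbf g^{\mathrm T}A\boldsymbol\xi}\le\mathrm Ee^{2tC_0|A\mathbf g|^2}\le e^{4tC_0F^2}.$$
Thus $|A\boldsymbol\xi|^2\le12C_0F^2$, except with probability $e^{-F^2/W^2}$.

Second, let $D$ be the diagonal part of $A^2$ and $v'=(D-A^2,-A\mathbf b)$. Then $\mathbf a_{v'}=D\mathbf x-A\mathbf a$, so
$$(A\boldsymbol\xi)^{\mathrm T}\mathbf a=\boldsymbol\xi^{\mathrm T}D\mathbf x-\boldsymbol\xi^{\mathrm T}\mathbf a_{v'}\ge\kappa F^2-\boldsymbol\xi^{\mathrm T}\mathbf a_{v'}.$$
If $|\mathbf a|\le F$, then $|\mathbf a_{v'}|^2+\|D-A^2\|_F^2\le4W^2F^2$. Apply Lemma A.1(b) to $v'$, with $\lambda=\kappa/(32C_0W^2)$ and $s=\lambda\kappa F^2/4$. Outside the exceptional event, $|\mathbf a|\le F$ implies $\boldsymbol\xi^{\mathrm T}\mathbf a_{v'}\le\kappa F^2/2$, and hence $|A\boldsymbol\xi||\mathbf a|\ge\kappa F^2/2$. Whether or not $|\mathbf a|\le F$, we conclude that $|\mathbf a|\ge c_0\kappa F$, with $c_0=(48C_0)^{-1/2}$.

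Third, apply Lemma A.1(b) to $(A,\mathbf b)$, with $\lambda=c_0^2\kappa^3/(32C_0)$ and $s=\lambda c_0^2\kappa^3F^2/8$. Together with $|\mathbf a|\ge c_0\kappa F$, this gives $\boldsymbol\xi^{\mathrm T}\mathbf a\le\kappa|\mathbf a|^2/4$. The right-hand side of (A.3) is then at least $c_0^2\kappa^3F^2/4$. $\square$

PROOF OF THEOREM 3.1. Put $r_0=C_1\kappa^{-3}(d/p)^{1/4}\log d$, with $C_1$ a large constant. Note that $p\le d$, $p\le1/\varepsilon$ and $1/p\le8\varepsilon$.

Let $\mathcal N$ be a $1/(dB)$-net of $\{\|v\|_*\le B\}$ for the norm $\|\cdot\|_*$. Let $\mathcal C$ be a $1/(dB^2)$-net of the unit $\ell_1$ ball of $\mathbb R^k$. We may take $\#\mathcal N\le(3dB^2)^{d^2}$ and $\#\mathcal C\le(3dB^2)^k$.

Given $(u_1,\dots,u_k)\in\mathcal N^k$, call a block of the uncontaminated sample *misleading* in either of two cases:

- one of its observations has $\max_i|\eta_i|>K$;
- some $\theta=(J,\mathbf h)=\sum_ts_tu_t$, with $(s_t)\in\mathcal C$, satisfies $\|J-J_0\|_F\ge r_0$ and $\rho_l(\theta)-\rho_l(\theta_0)<c_1\kappa^3r_0^2$.

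A clean block is a single observation from an Ising model on $pd$ spins with block diagonal interactions. We apply Lemma A.2 to that model, with $W=2B$ and $F^2=p\|J-J_0\|_F^2$. By C2, a block is misleading with probability at most
$$\delta+3(3dB^2)^k\exp\{-c_1\kappa^6pr_0^2/(4B^2)\}\le2\delta.$$
The last step holds for large $C_1$, since $k\log(3dB^2)\le C\sqrt{pd}\log d$, while the exponent has size at least $cC_1^2\sqrt{pd}\log d$.

By assumption, $n'\ge Ckd^2\log d$. Hoeffding's inequality and a union bound show that, with probability at least $0.95$, every element of $\mathcal N^k$ has at most $3\delta n'$ misleading blocks. Assume this event and that of Proposition A.1, and let $u_t\in\mathcal N$ be nearest to $v_t$.

Each $\hat\theta_l$ is within $2/(dB)$, in $\|\cdot\|_*$, of some $\sum_ts_tu_t$ with $(s_t)\in\mathcal C$. On the ball of radius $B$, the function $\rho_l$ is $6dB$-Lipschitz. This approximation therefore changes $\rho_l$ by at most $12$, and $\hat J_l$ by at most $1$ in Frobenius norm. For large $C_1$, we have $c_1\kappa^3r_0^2>64B^2d/k+12$ and $r_0\ge1$. Hence
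$$\|\hat J_l-J_0\|_F\le2r_0\tag{A.4}$$
for every block that is unaltered, is not misleading and satisfies (A.1).

The fraction of altered blocks is at most $p\varepsilon\le1/2-5\delta$, so (A.4) holds for more than half of the blocks. The ball that defines $\hat J$ then has radius at most $4r_0$ and contains a fit satisfying (A.4). Thus $\|\hat J-J_0\|_F\le6r_0$, and (8) completes the proof. $\square$

The next proof conditions on a set of sites in order to reduce the width, a device from [8].

LEMMA A.3. *Let $\theta_0$ have width at most $L$, and let $f=\frac12\mathbf x^{\mathrm T}A\mathbf x+\mathbf b^{\mathrm T}\mathbf x+b_0$ with $(A,\mathbf b)\in\mathbb V$. Then $P_0(|f|\ge c\|A\|_F)\ge c$.*

PROOF. Call a set $\mathcal I$ *weakly coupled* if $\sum_{j\in\mathcal I}|J_{0,ij}|\le1/2$ for all $i\in\mathcal I$. For any weights $w_i\ge0$, some weakly coupled set carries at least a fraction $1/(8L)$ of the total weight. To see this, select each site with probability $1/(4L)$ and discard those that violate the bound. By Markov's inequality, a selected site survives with probability at least $1/2$.

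Fix such a set and let a prime denote conditioning on the spins outside it. Gradients are taken over $\mathcal I$. Write $a_i=\partial_if$ and $\sigma^2=\mathrm E'\sum_{i\in\mathcal I}a_i^2$. We claim that
$$P'(|f|\ge c\sigma)\ge c.\tag{A.5}$$

By (A.2), the conditional covariance of $f$ and $\sum_{i\in\mathcal I}\xi_ia_i$ is at least $c\sigma^2$. Lemma A.1(c) and the Cauchy–Schwarz inequality give
$$\operatorname{Var}'f\ge c\sigma^4/(\sigma^2+\|A_{\mathcal I\mathcal I}\|_F^2).$$
Applied to the linear function $a_i$, this yields $\operatorname{Var}'a_i\ge c\sum_{j\in\mathcal I}A_{ij}^2$. Hence $\sigma^2\ge c\|A_{\mathcal I\mathcal I}\|_F^2$, and so $\operatorname{Var}'f\ge c\sigma^2$.

The Glauber dynamics on $\mathcal I$ contracts the Hamming distance by the factor $1-1/(2\#\mathcal I)$. Its spectral gap is therefore at least $1/(2\#\mathcal I)$ ([19], Theorem 13.1), which gives $\operatorname{Var}'g\le2\mathrm E'|\nabla g|^2$ for all $g$. For centered $g$, apply this to $g^2$ and use $|\partial_i(g^2)|\le2|\partial_ig|(|g|+|\partial_ig|)$. The Cauchy–Schwarz inequality then gives $\mathrm E'g^4\le C\mathrm E'|\nabla g|^4$.

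Taking $g=a_i-\mathrm E'a_i$ shows that $\mathrm E'a_i^4\le C(\mathrm E'a_i^2)^2$. Taking $g=f-\mathrm E'f$ and using Minkowski's inequality, we get $\mathrm E'g^4\le C\sigma^4$. Thus $\mathrm E'f^4\le C(\mathrm E'f^2)^2$ and $\mathrm E'f^2\ge c\sigma^2$. The Paley–Zygmund inequality proves (A.5).

Let $A_i$ be the $i$th row of $A$. Apply (A.5) to the function $a_i$, with weights $w_j=A_{ij}^2$, to obtain $P_0(|a_i|\ge c|A_i|)\ge c$. Next choose $\mathcal I$ for the weights $w_i=|A_i|^2$, and put $Y=\mathrm E'\sum_{i\in\mathcal I}\min(a_i^2,|A_i|^2)$. Then $Y\le\|A\|_F^2$ and $\mathrm E_0Y\ge c\|A\|_F^2$. It follows that $\sigma^2\ge Y\ge c\|A\|_F^2$ with probability at least $c$, and (A.5) finishes the proof. $\square$

PROOF OF THEOREM 3.2. The class $\mathcal Q$ has Vapnik–Chervonenkis dimension at most $d^2$. The expected uniform deviation of the clean empirical measure over $\mathcal Q$ is therefore at most $Cd/\sqrt n$ ([26], Theorem 8.3.23). With probability at least $0.9$, the value of (6) at $\theta_0$ is at most $\varepsilon+Cd/\sqrt n$. Since $\{P_{\tilde\theta}>P_0\}\in\mathcal Q$,
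$$d_{\mathrm{TV}}(P_{\tilde\theta},P_0)\le2(\varepsilon+Cd/\sqrt n).$$
On the other hand, Lemma A.3 with $f=\log(P_{\tilde\theta}/P_0)$ gives
$$2d_{\mathrm{TV}}(P_{\tilde\theta},P_0)=\mathrm E_0|e^f-1|\ge c\min(1,\|\tilde J-J_0\|_F).$$
The two inequalities prove the theorem. $\square$

**A.2. Proof of the computational lower bound.** Fix $\tau\in(1/2,\alpha)$ with $\gamma<2-1/\tau$, and put $r=\lceil\exp(m^{2\tau-1})\rceil$. Throughout, $m$ is large, $S\ne\emptyset$, $\omega\in\{0,\omega_1\}$ and $\nu=1-\omega^2$. Constants do not depend on $m$ or $S$. A quantity is *moderate* if it has an explicit bound $\exp\{O(m^\tau\log m)\}$ that does not depend on $S$ or $\omega$.

For two laws on a finite set, define
$$\Delta_\zeta(Q,P)=\sum_x\{(1-\zeta)P(x)-Q(x)\}_+.$$
This quantity does not increase when a common Markov kernel is applied to both laws, and
$$\Delta_{\zeta+\zeta'}(Q,P_2)\le\Delta_\zeta(Q,P_1)+\Delta_{\zeta'}(P_1,P_2).$$
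Consequently, $\Delta_{R\zeta}(Q^{\otimes R},P^{\otimes R})\le R\Delta_\zeta(Q,P)$. Moreover, $Q$ is within total variation distance $\Delta_\zeta(Q,P)$ of $(1-\zeta)P+\zeta P'$, where $P'$ is proportional to $\{Q-(1-\zeta)P\}_+$.

We first construct a model of large width and then reduce its width. The interpolation of a parity goes back to [1] and was used for the hardness of learning halfspaces in [9]. The quadratic penalty is from [23]. Curie–Weiss blocks serve as single spins in [13] and in [22], which deal with sampling and with learning to sample.

*The polynomials.* Let $\mathcal J$ be the set of integers within $m^\tau$ of $|S|/2$, and let $D=\lfloor2m^\tau\rfloor+1$. Call $z$ *central* if $|z|_S\in\mathcal J$. By Hoeffding's inequality, a uniform $z$ fails to be central with probability at most $8/r^2$. The polynomials
$$f_S(z)=\sum_{j\in\mathcal J}(-1)^j\prod_{j'\in\mathcal J\setminus\{j\}}\frac{|z|_S-j'}{j-j'},\qquad g_S(z)=\prod_{j\in\mathcal J}(|z|_S-j)$$
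have degree at most $D$. For central $z$, we have $f_S(z)=\chi_S(z)$ and $g_S(z)=0$. For other $z$, we have $|g_S(z)|\ge1$. Both polynomials are bounded by $Dm^D$ on the cube. By Möbius inversion, their coefficients on the monomials $z_T=\prod_{j\in T}z_j$, $|T|\le D$, are moderate.

*The model of large width.* Let $\mathbf s$ consist of a spin $s_0$ and of spins $s_{l,T}$, for $1\le l\le r$ and $1\le|T|\le D$. Their number $N_0$ is moderate. Put $w_{l,T}=(1+s_0s_{l,T})/2$ and $w_{l,\emptyset}=1$. We say that $\mathbf s$ *encodes* $z^{(1)},\dots,z^{(r)}$ if $w_{l,T}=z^{(l)}_T$ for all $l$ and $T$. Let $\mathcal S$ be the set of all such encodings.

Let $f_l$ and $g_l$ be obtained from $f_S$ and $g_S$ by writing $w_{l,T}$ in place of $z_T$. On $\{0,1\}^3$, the function $\psi(w,w',w'')=ww'-2w''(w+w')+3w''$ vanishes if $w''=ww'$ and is at least one otherwise. Define
$$\Pi(\mathbf s)=\sum_l\Big\{g_l^2+\sum_{|T|\ge2}\psi(w_{l,T\setminus\{\max T\}},w_{l,\{\max T\}},w_{l,T})\Big\},\qquad \mu(\mathbf s)=\frac{\omega s_0}{\sqrt r}\sum_lf_l.$$
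Then $\Pi=0$ if $\mathbf s$ encodes $r$ central points, and $\Pi\ge1$ otherwise. Since $s_0w_{l,T}=(s_0+s_{l,T})/2$, the function $\mu$ is a linear form in $\mathbf s$, and $\Pi$ is a quadratic form.

Let $\Lambda_0\ge r$ be a moderate integer that bounds the sum of the absolute coefficients of $\mu$. Add $N=\Lambda_0^4$ *response spins* $\mathbf y$, put $u=N^{-1/2}\sum_iy_i$, and let $\pi\propto e^H$, where
$$H(\mathbf s,\mathbf y)=-(N_0+m)\Pi(\mathbf s)+\frac{u^2}2-\frac{(u-\mu(\mathbf s))^2}{2(1+\nu)}.\tag{A.6}$$
This is a zero-field Ising model. Any two response spins have interaction $\beta_\omega/N$, where $\beta_\omega=\nu/(1+\nu)\le1/2$.

*The simulation.* Let $\Gamma_g$ be the law of $N$ independent spins with field $g/\sqrt N$. Given $r$ noisy parities $(z^{(l)},e_l)$, draw $s_0$ uniformly and let $\mathbf s$ encode the $z^{(l)}$. Then draw $\mathbf y$ from $\Gamma_{\hat\mu}$, with $\hat\mu=s_0r^{-1/2}\sum_le_l$. This requires no knowledge of $S$ or $\omega$. Denote the law of $(\mathbf s,\mathbf y)$ by $Q$.

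LEMMA A.4. *For some $\zeta\le Cm^{3/2}/\sqrt r$, we have $\Delta_\zeta(Q,\pi)\le Ce^{-m/2}$.*

PROOF. From $t^2/2-t^4/12\le\log\cosh t\le t^2/2$, we get
$$(1-g^4/N)\,\Gamma_g(\mathbf y)\le2^{-N}e^{gu-g^2/2}\le\Gamma_g(\mathbf y).\tag{A.7}$$
For $G\sim N(\mu,\nu)$,
$$\mathrm Ee^{Gu-G^2/2}=(1+\nu)^{-1/2}\exp\Big\{\frac{u^2}2-\frac{(u-\mu)^2}{2(1+\nu)}\Big\}.$$
Hence $\pi$ is proportional to
$$\pi^*(\mathbf s,\mathbf y)=(\#\mathcal S)^{-1}e^{-(N_0+m)\Pi(\mathbf s)}\,2^{-N}\mathrm Ee^{Gu-G^2/2}.$$

Let $E=\{\Pi=0,\ |\mu|\le\sqrt m,\ |u|\le3\sqrt m\}$. By the upper bound in (A.7), the set $\{\Pi\ge1\}$ has $\pi^*$-mass at most $e^{-m}$. On $\{\Pi=0\}$, we have $\mu=\omega s_0r^{-1/2}\sum_l\chi_S(z^{(l)})$, and the signs $\chi_S(z^{(l)})$ are independent and uniform under the uniform law on $\mathcal S$. Under $\Gamma_g$, the mean of $u$ is at most $|g|$ in absolute value. Sub-Gaussian tail bounds for $\mu$, for $G-\mu$ and for $u$ about its mean give $\pi^*(E^c)\le Ce^{-m/2}$. By the lower bound in (A.7), the total mass of $\pi^*$ is at least
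$$(1-8/r-2e^{-m/2})(1-Cm^2/N)\ge1-C/r.$$
It therefore suffices to show that $Q\ge(1-Cm^{3/2}/\sqrt r)\pi^*$ on $E$.

Fix a point of $E$. Given $\mathbf s$, the variable $Y=\hat\mu-\mu$ is a sum of $r$ independent centered terms, each bounded by $2/\sqrt r$, with total variance $\nu$. By (A.7),
$$Q(\mathbf s,\mathbf y)\ge(\#\mathcal S)^{-1}2^{-N}e^{u^2/2}\,\mathrm Ee^{-(Y-t)^2/2},\qquad t=u-\mu.$$
Put $\lambda=t/(1+\nu)$, so that $|\lambda|\le4\sqrt m$, and let $\mathrm E_\lambda$ refer to the law tilted by $e^{\lambda Y}$. Completing the square,
$$\mathrm Ee^{-(Y-t)^2/2}=e^{(\lambda^2\nu^2-t^2)/2}\;\mathrm Ee^{\lambda Y}\;\mathrm E_\lambda e^{-(Y-\lambda\nu)^2/2}.$$
The third derivative of $\lambda\mapsto\log\mathrm Ee^{\lambda Y}$ is bounded by $C/\sqrt r$. Thus $\log\mathrm Ee^{\lambda Y}=\lambda^2\nu/2+O(m^{3/2}/\sqrt r)$, and the tilted mean and variance of $Y$ are $\lambda\nu$ and $\nu$, up to $O(m/\sqrt r)$. The terms of $Y$ remain independent under the tilt. Lindeberg's replacement argument then shows that the last factor is $(1+\nu)^{-1/2}+O(m/\sqrt r)$. Altogether,
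$$\mathrm Ee^{-(Y-t)^2/2}=\{1+O(m^{3/2}/\sqrt r)\}(1+\nu)^{-1/2}e^{-t^2/(2(1+\nu))},$$
which is the required bound. $\square$

LEMMA A.5. *There exist a zero-field Ising model $P$ of width at most $L$, on a moderate number of spins, and a Markov kernel $\mathcal K$, such that $\Delta_{C/r}(\mathcal K\pi,P)\le e^{-m}$. The kernel does not depend on $S$ or $\omega$ and can be simulated in moderate time. The model $P$ contains the response spins, with mutual interactions $\beta_\omega/N$.*

PROOF. Remove from $H$ the squares of single spins, which are constant. Let $\Lambda\ge\max(r,N_0)$ be a moderate bound for the sum of the absolute values of the remaining coefficients. Let $N_1$ be the least odd integer above $\Lambda^6$. Fix $\beta\in(1,L)$ and let $x_\beta>0$ solve $x_\beta=\tanh(\beta x_\beta)$.

Consider a block of $N_1$ spins with mean $\bar x$ and law proportional to $\exp(\beta N_1\bar x^2/2)$. The sign of $\bar x$ is uniform. On $[0,1]$, the sum of $\beta x^2/2$ and the entropy of a spin with mean $x$ has a unique and nondegenerate maximum at $x_\beta$. The entropy bounds for binomial coefficients therefore give
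$$P\big(\big||\bar x|-x_\beta\big|>N_1^{-1/3}\big)\le CN_1^2\exp(-cN_1^{1/3}).\tag{A.8}$$

The kernel $\mathcal K$ leaves $\mathbf y$ unchanged. It replaces each coordinate $s_j$ of $\mathbf s$ by an independent block, conditioned on $\operatorname{sign}\bar x_j=s_j$. A block is simulated by first drawing its mean. With $\sigma_j=\bar x_j/x_\beta$, define
$$P\propto\exp\Big\{\sum_j\beta N_1\bar x_j^2/2+H(\boldsymbol\sigma,\mathbf y)\Big\}.$$
The absolute interactions of a block spin add up to at most $\beta+C\Lambda/N_1$. Those of a response spin add up to at most $1/2+C\Lambda_0/\sqrt N$. Both sums are below $L$ for large $m$.

The density of $P$ with respect to $\mathcal K\pi$ is proportional to $e^U$, where $U=H(\boldsymbol\sigma,\mathbf y)-H(\mathbf s,\mathbf y)$. We always have $|U|\le C\Lambda$. By (A.8), $|U|\le C/\Lambda$ outside a set of $\mathcal K\pi$-probability at most $e^{-c\Lambda^2}$. That set has $P$-probability at most $e^{C\Lambda-c\Lambda^2}\le e^{-m}$. On its complement, the density is at most $1+C/\Lambda$. $\square$

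PROOF OF THEOREM 4.1. Let $R=\lceil r^{1/3}\rceil$ and $P_0=P^{\otimes R}$. This is a zero-field Ising model of width at most $L$. Its dimension $d=R(N_0N_1+N)$ is moderate, tends to infinity and does not depend on $S$ or $\omega$.

By Lemmas A.4 and A.5, the law $(\mathcal KQ)^{\otimes R}$ is within total variation distance $e^{-m/3}$ of $(1-\zeta)P_0+\zeta P'$, for some $P'$ and some $\zeta\le CRm^{3/2}/\sqrt r$. For large $m$, we have $\zeta\le\varepsilon$, so this mixture is a gross error contamination of $P_0$ at level $\varepsilon$.

Suppose that $\check J$ has the property in the statement. From the noisy parities, we generate as many independent draws from $(\mathcal KQ)^{\otimes R}$ as it requires. Their number is $d^{O(1)}=e^{o(m)}$. Hence $\|\check J-J_0\|_F\le\exp\{(\log d)^\gamma\}$ with probability at least $3/4-o(1)$. The event $S=\emptyset$ and rounding errors in the simulation are absorbed in the $o(1)$.

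Consider the entries of $J_0$ that join two response spins of the same copy. They all equal $\beta_\omega/N$, and $\beta_0-\beta_{\omega_1}\ge\omega_1^2/4$. The two possible arrays are known, and their Frobenius distance is at least
$$\frac{\omega_1^2}4\sqrt{R(1-1/N)}\ge c\exp(m^{2\tau-1}/6).$$
Since $\tau\gamma<2\tau-1$, we have $(\log d)^\gamma=O(m^{\tau\gamma}\log m)=o(m^{2\tau-1})$. Choosing the array nearer to the corresponding entries of $\check J$ thus identifies $\omega$ with probability at least $3/4-o(1)$, under either hypothesis. The total running time is $\exp\{O(m^\tau\log m)\}\le2^{m^\alpha}$, which contradicts H($\alpha$). $\square$
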